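\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title[The Rayleigh gas on the line]{The Kolmogorov property for a light or
heavy particle in an ideal gas on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A point particle of mass $M$ moves on the whole line in an infinite ideal gas
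of atoms of mass $1$ in thermal equilibrium, with no wall or confining force.
We show that for every $M\ne1$, and in particular for a particle lighter than
the atoms, the system seen from the particle has the Kolmogorov property. The
system in the laboratory frame, which preserves an infinite measure, is
conservative and ergodic. Both facts follow by the Hopf argument from a
stronger one: two half-lines of the trajectory of the particle that are
separated by any positive time have no event in common.
\end{abstract}

\maketitle

\section{Introduction}

The Rayleigh gas is the simplest mechanical model of a particle in a heat
bath. One distinguished particle, the \emph{molecule}, collides elastically
with infinitely many \emph{atoms} that do not interact with each other. All
randomness lies in the initial state, and the basic question is whether the
gas makes the molecule forget that state. The difficulty is that the molecule
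can meet the same atom again after an arbitrarily long time, so the gas keeps a
record of its past.

On the line the model is explicitly solvable when all masses are equal
\cite{Harris,Spitzer}, and recollisions become negligible in a suitable limit
of large mass \cite{Holley,DGL}. For fixed unequal masses, ergodicity and even
the Bernoulli property have been established in variants where the molecule is
held near the origin. It is confined by barriers that the atoms can cross in
\cite{GLR,ErdosTuyen}. In \cite{BPPSS,Boldrighini} it is heavier than the
atoms and moves on a half-line between a wall and the gas. For the free
molecule on the whole line, Sinai and Soloveichik \cite{SinaiSoloveichik} and
Sz\'asz and T\'oth \cite{SzaszToth} bounded the variance of the displacement.
The open problems of the theory are surveyed in \cite{SzaszTothSurvey}; see
also \cite{BalintTothToth}, which concerns very light molecules. To our
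knowledge the literature does not establish ergodicity of the free model for
any fixed unequal masses. We prove the Kolmogorov property for all of them.

The proof has the shape of the Hopf argument \cite{Hopf}. Adding a fast
incoming atom changes the future of the molecule but not its past, and adding a
fast outgoing atom changes its past but not its future. These two operations
take the place of moves along unstable and stable manifolds. We show that
together they can reset the molecule and remove the atom next to it, however
slow that atom is. As a result we never need to estimate recollisions with slow
atoms.

Steering the molecule with incoming atoms is a device familiar from the
confined models \cite{GLR,BPPSS,ErdosTuyen}. A light molecule presents a
particular obstacle to it. A fast atom that strikes such a molecule does not
rebound, but follows it, and a light molecule cannot be brought to rest by a
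single head-on collision. We deal with this by using further atoms to imitate
the walls of a cage, inside which the molecule bounces until it has driven out
every atom.

\subsection{The model and the results}
We choose units in which the mass of an atom, the density and the temperature
are $1$. The molecule has mass $M>0$, and \emph{throughout we assume $M\ne1$}.
Thus
\[
\kappa:=\frac{1-M}{1+M}\in(-1,1)\setminus\{0\},
\]
and the molecule is lighter than the atoms when $\kappa>0$. Particles move
freely, except that a collision of the molecule (velocity $V$) with an atom
(velocity $v$) produces the velocities
\begin{equation}\label{eq:collision}
V'=-\kappa V+(1+\kappa)v,\qquad v'=(1-\kappa)V+\kappa v .
\end{equation}
This preserves $MV^2+v^2$, and $v'-V'=-(v-V)$.

We identify $(q,v)\in\R^2$ with the \emph{line} $t\mapsto q+vt$ in space-time.
A \emph{configuration} is a set $\xi$ of lines of which only finitely many meet
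any compact subset of space-time. A \emph{state} $\omega=(x,V,\xi)$ consists of
the initial line $(x,V)$ of the molecule and the configuration of initial lines
of the atoms. For a finite set $\eta$ of lines we write
$\omega+\eta:=(x,V,\xi\cup\eta)$. Let $\gamma$ and $\gamma_M$ be the centered
Gaussian laws of variance $1$ and $1/M$, and let $\Pi$ be the Poisson process
on $\R^2$ with intensity $dq\,\gamma(dv)$. The Gibbs measure on the space $X$
of states is
\[
\lambda:=dx\otimes\gamma_M\otimes\Pi .
\]

A state is \emph{regular} if no atom starts at $x$ and the motion is defined
for all $t\in\R$, with finitely many collisions in bounded time intervals, each
involving exactly one atom and having $v\ne V$. The \emph{trajectory}
$x_\omega(t)$ is then the position of the molecule at time $t$. Almost every
state is regular, and the resulting flow $T^t$ preserves $\lambda$
(Lemma~\ref{lem:flow}).

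The flow commutes with translations of the line. The quotient $\Omega:=X/\R$,
with the probability measure $\mu:=\gamma_M\otimes\Pi$, is the gas \emph{seen
from the molecule}. For $L>0$ the quotient $X_L:=X/L\Z$ also records the
position of the molecule modulo $L$, and it carries the probability measure
$L^{-1}dx\otimes\mu$.

\begin{theorem}\label{thm:main}
Let $M>0$, $M\ne1$.
\begin{enumerate}
\item For every $t\ne0$, $T^t$ is a Kolmogorov automorphism of $\Omega$ and of
every $X_L$. In particular, the flow on these spaces is mixing of all orders.
\item The flow on $(X,\lambda)$ is conservative and ergodic.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Suppose the law of the initial state is absolutely continuous with respect to
$\lambda$.
\begin{enumerate}
\item As $t\to\infty$, the probability that $x_\omega(t)\bmod L\in A$ and
$\dot x_\omega(t)\in B$ tends to $L^{-1}|A|\,\gamma_M(B)$, for all Borel sets
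$A\subset\R/L\Z$ and $B\subset\R$.
\item If $A,B\subset\R$ have finite positive length, then the ratio of the
times that the molecule spends in $A$ and in $B$ up to time $t$ tends almost
surely to $|A|/|B|$.
\end{enumerate}
\end{corollary}

For $J\subset\R$ let $\F_J$ be the completed $\sigma$-algebra on $X$ generated
by $x_\omega(t)$, $t\in J$. The following theorem is the source of all the
above.

\begin{theorem}[Joint ergodicity of past and future]\label{thm:joint}
Let $M>0$, $M\ne1$, and $\tau>0$. A function on $X$ that is measurable with
respect to both $\F_{(-\infty,0]}$ and $\F_{[\tau,\infty)}$ is constant a.e.
\end{theorem}

The term ``joint ergodicity'' is taken from Coud\`ene, Hasselblatt and
Troubetzkoy \cite{CHT}, who use it for stable and unstable partitions that need
not consist of manifolds. The gap $\tau$ cannot be omitted, since the initial
position and velocity of the molecule are determined by either half of its
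trajectory.

The paper proceeds in four steps.
\begin{itemize}
\item The trajectory of the molecule determines the whole state
(Proposition~\ref{prop:generates}).
\item Because of this, Theorem~\ref{thm:joint} implies Theorem~\ref{thm:main}
(Section~\ref{sec:hopf}).
\item Finitely many atoms suffice to move a resting molecule, and to let it
expel a resting atom (Proposition~\ref{prop:loop}).
\item Run at high speed, these maneuvers join the past of one typical state to
the future of another, which proves Theorem~\ref{thm:joint}
(Section~\ref{sec:joint}).
\end{itemize}
The argument gives no rate of mixing, and it does not reach the strongest
property known for the confined models.

\begin{problem}
Is the flow on $\Omega$ a Bernoulli flow?
\end{problem}

\subsection{Ergodicity and related notions}
The \emph{Pinsker $\sigma$-algebra} of an automorphism $T$ of a Lebesgue
probability space is its largest factor of zero entropy. It is the same for $T$
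and $T^{-1}$. We use the following results of Rokhlin and Sinai
\cite{RokhlinSinai,Rokhlin}.

\begin{theorem}\label{thm:RS}
If $\A$ is a $\sigma$-algebra such that $T^{-1}\A\subset\A$ and
$\bigvee_{n\ge0}T^n\A$ is the full $\sigma$-algebra, then $\A$ contains the
Pinsker $\sigma$-algebra. The latter is trivial if and only if $T$ is a
Kolmogorov automorphism, and then $T$ is mixing of all orders.
\end{theorem}

In infinite measure we use two other classical facts. By Atkinson's theorem
\cite{Atkinson}, the skew product $(x,y)\mapsto(x+f(y),Ty)$ over an ergodic
probability-preserving automorphism is conservative if $f\in L^1$ has mean
zero. Hopf's ratio ergodic theorem \cite[\S2.2]{Aaronson} concerns a
conservative automorphism $S$ of a $\sigma$-finite measure space $(X,\lambda)$,
with invariant $\sigma$-algebra $\mathcal I$. It says that if $p>0$ and $hp$
are integrable, then $\sum_{k\ge0}p\circ S^k=\infty$ a.e.\ and
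\begin{equation}\label{eq:ratio}
\frac{\sum_{k=0}^{N-1}(hp)\circ S^k}{\sum_{k=0}^{N-1}p\circ S^k}
\xrightarrow[N\to\infty]{\text{a.e.}}E_{p\lambda}[h\mid\mathcal I].
\end{equation}

About the Poisson process we need the Mecke formula
\cite[Chapter~4]{LastPenrose}. If $\Lambda$ is the intensity, $F\ge0$, and the
sum is over ordered $n$-tuples $\eta$ of distinct points of $\xi$, then
\begin{equation}\label{eq:mecke}
\int\sum_{\eta}F(\eta,\xi\setminus\eta)\,\Pi(d\xi)
=\iint F(\eta,\xi)\,\Lambda^n(d\eta)\,\Pi(d\xi).
\end{equation}
Let $N$ be a $\Pi$-null set. Taking $F=1_N(\xi\cup\eta)$ and $F=1_N(\xi)$
shows that almost every $\xi$ has these two properties:
\begin{itemize}
\item[(I)] $\xi\cup\eta\notin N$ for every $n$ and Lebesgue-a.e.\
$\eta\in(\R^2)^n$;
\item[(D)] $\xi\setminus\zeta\notin N$ for every finite $\zeta\subset\xi$.
\end{itemize}

\section{The trajectory of the molecule determines the gas}

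The existence of the equilibrium dynamics is well known. We include the short
argument.

\begin{lemma}\label{lem:flow}
Almost every state is regular, and the flow preserves $\mu$ and $\lambda$. For
almost every $\omega$ the limits of $x_\omega(t)/t$ as $t\to+\infty$ and as
$t\to-\infty$ exist and are equal, and there is a $C_\omega<\infty$ with
\begin{equation}\label{eq:linear}
|x_\omega(t)-x_\omega(0)|\le C_\omega|t|\qquad\text{for all }t\in\R .
\end{equation}
\end{lemma}

\begin{proof}
First let the atoms pass through the molecule. On $\Omega$ this free flow keeps
$V$ fixed and sends each atom $(q,v)$ to $(q+(v-V)t,v)$, so it preserves $\mu$.
Given $V$, the times at which an atom is at the origin form a Poisson process
of rate $\int|v-V|\,\gamma(dv)$. Hence the free flow is a special flow over the
set $\Sigma$ of states $(V,\xi\cup\{(0,v)\})$, with a return map $R$ and a roof
function $r>0$. By \eqref{eq:mecke}, the $R$-invariant measure on $\Sigma$ is
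the finite measure
\[
\nu=|v-V|\,\gamma(dv)\,\gamma_M(dV)\,\Pi(d\xi).
\]
The collision rule \eqref{eq:collision} defines an involution $C$ of $\Sigma$.
It has determinant $-1$ in $(V,v)$ and preserves $|v-V|$ and $MV^2+v^2$, so it
preserves $\nu$. The true dynamics is the special flow over $C\circ R$ under
the same roof. By Poincar\'e recurrence, the sums of $r$ along almost every
orbit of $C\circ R$ diverge in both directions. So this flow is defined a.e.\
for all times, and it preserves $\mu$.

The flow on $X=\R\times\Omega$ is the skew product that adds
$\int_0^tV\circ T^u\,du$ to $x$, so it preserves $\lambda$. The Birkhoff
ergodic theorem for $V$ gives the statement about limits. Since $x_\omega$ is
piecewise linear, \eqref{eq:linear} follows.
\end{proof}

\begin{proposition}\label{prop:generates}
$\F_\R$ is the full $\sigma$-algebra of $X$. Likewise, the process
$(x_\omega(t)\bmod L)_{t\in\R}$ generates the full $\sigma$-algebra of $X_L$.
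\end{proposition}

\begin{proof}
Let $w(\omega)$ be the limit in Lemma~\ref{lem:flow}. Suppose that a line
$\ell=(q,v)\in\xi$ does not meet the graph of $x_\omega$. Then it stays on one
side of this graph for all $t\in\R$, which forces $v=w(\omega)$. Moreover, this
atom never collides, so removing it leaves the trajectory unchanged, and
$v=w(x,V,\xi\setminus\{\ell\})$. By \eqref{eq:mecke} the expected number of
atoms with this last property is zero, because $\gamma$ gives no mass to
points. So on a conull Borel set of regular states, every line of $\xi$ meets
the graph of $x_\omega$. It suffices to show that $\omega\mapsto x_\omega$ is
injective on this set.

Let $\omega=(x,V,\xi)$ and $\omega'=(x,V,\xi')$ be two such states with the
same trajectory. For a line $\ell$, let $N_\ell(t)$ and $N'_\ell(t)$ be the
numbers of atoms that travel on $\ell$ at time $t$ in the two systems. By
\eqref{eq:collision}, every collision changes both velocities involved. Thus
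the collisions are exactly the corners of the trajectory, and each corner
determines the incoming and the outgoing line of the atom. It follows that
$N_\ell-N'_\ell$ is the same at all noncollision times.

If $\ell\in\xi\setminus\xi'$, then $N_\ell(t)\ge1$ at all these times. Take a
time at which $\ell$ meets the trajectory. By regularity, exactly one atom
arrives on $\ell$ at this time, and the collision takes it off $\ell$. So
$N_\ell=0$ immediately afterwards, a contradiction. Hence $\xi\subset\xi'$, and
$\xi=\xi'$ by symmetry.

The claim for $X_L$ follows because a continuous path is determined, up to a
translation in $L\Z$, by its values modulo $L$.
\end{proof}

\section{Joint ergodicity yields the Kolmogorov property}\label{sec:hopf}

We assume Theorem~\ref{thm:joint} in this section. Its proof in
Sections~\ref{sec:cages} and~\ref{sec:joint} does not use anything proved here.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
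(1) Fix $\tau>0$. On $X_L$, let $\A^+$ be generated by $x_\omega(t)\bmod L$ for
$t\ge\tau$, and let $\A^-$ be generated by the same variables for $t\le0$. By
Proposition~\ref{prop:generates}, Theorem~\ref{thm:RS} applies to
$(T^\tau,\A^+)$ and to $(T^{-\tau},\A^-)$. So the Pinsker $\sigma$-algebra of
$T^{\pm\tau}$ is contained in $\A^+\cap\A^-$. A function measurable with
respect to this intersection lifts to a function on $X$ as in
Theorem~\ref{thm:joint}, and is therefore constant. Thus $T^{\pm\tau}$ is a
Kolmogorov automorphism of $X_L$, and hence of its factor $\Omega$. Mixing of
all orders passes from $T^1$ to the flow, since for bounded $f$ the set
$\{f\circ T^u:0\le u\le1\}$ is compact in $L^1$.

(2) The map $S:=T^1$ of $X=\R\times\Omega$ is a skew product over an
automorphism that is ergodic by (1). The cocycle $\int_0^1V\circ T^u\,du$ is
integrable and has mean zero, so $S$ is conservative by Atkinson's theorem.

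Let $p(\omega):=(1+x^2)^{-1}$, and let $h$ be bounded and
$\F_{[-n,n]}$-measurable. The denominator in \eqref{eq:ratio} diverges, so the
terms with $k\le n$ can be dropped from both sums without changing the limit.
Hence $E_{p\lambda}[h\mid\mathcal I]$ is $\F_{[1,\infty)}$-measurable. The same
reasoning for $S^{-1}$, which has the same invariant sets, shows that it is
$\F_{(-\infty,0]}$-measurable. By Theorem~\ref{thm:joint} it is constant. As
$n$ varies, such $h$ are dense in $L^1(p\lambda)$ by
Proposition~\ref{prop:generates}. So $\mathcal I$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first assertion is mixing on $X_L$, applied to the density of the initial
law. For the second, apply \eqref{eq:ratio} with $S=T^1$ to the integrable
functions $\int_0^11_A(x_\omega(u))\,du$ and $\int_0^11_B(x_\omega(u))\,du$.
Their integrals are $|A|$ and $|B|$.
\end{proof}

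\section{Cages and scenarios}\label{sec:cages}

This section is deterministic and concerns finitely many particles.

\begin{definition}
A \emph{scenario} is a motion of the molecule and finitely many atoms during a
time interval $[0,\sigma]$ that has finitely many collisions, none at time $0$
or $\sigma$, each involving exactly one atom and having $v\ne V$.
\end{definition}

Multiplying all velocities by $s>0$ turns a scenario on $[0,\sigma]$ into one
on $[0,\sigma/s]$. The time reversal of a scenario is again a scenario.

\begin{lemma}\label{lem:stable}
Consider a scenario in which the molecule starts on the line $\ell_0$ and the
atoms start on $\ell_1,\dots,\ell_n$. All nearby initial lines $\ell_i'$
produce a scenario on the same time interval, with the same sequence of
colliding atoms. The paths and the final velocities depend continuously on the
$\ell_i'$. The final line of the molecule is
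\[
\sum_{i=0}^n o_i\,\ell_i'\in\R^2,
\]
where the real numbers $o_i$ depend only on that sequence.
\end{lemma}

\begin{proof}
Each collision is a transverse intersection of two lines, at a time when all
other atoms are at positive distance from the molecule. This gives the first
two claims by induction on the collisions. In each formula of
\eqref{eq:collision} the coefficients add up to $1$, and all four lines at a
collision pass through the same point of space-time. So the intercepts $q$
transform by the same formulas as the velocities. Thus \eqref{eq:collision}
holds for the lines themselves, viewed as vectors in $\R^2$, and the last claim
follows.
\end{proof}

A \emph{cage} is a compact interval $[\alpha,\beta]$. An atom is
\emph{incoming} if it is outside the cage and moves toward it, and
\emph{outgoing} if it is outside the cage and moves away from it. As long as
the molecule stays in the cage, an outgoing atom has no collision in its future
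and an incoming atom has none in its past.

The cage has no walls, but atoms can imitate them. Suppose the molecule arrives
at $\beta$ with velocity $V>0$, and let $1\le\theta<1/|\kappa|$. We introduce a
new atom, on the line that reaches $\beta$ at the same moment with velocity
\[
v=-\frac{\theta-\kappa}{1+\kappa}\,V<0 .
\]
By \eqref{eq:collision},
\[
V'=-\theta V,\qquad v'=\frac{1-\kappa\theta}{1+\kappa}\,V>0 .
\]
The new atom is incoming at all earlier times and outgoing at all later times.
We call this a \emph{reflection with ratio $\theta$}, and we define reflections
at $\alpha$ symmetrically. For $\theta=1$ the atom leaves with speed $M|V|$.

We say that the molecule is \emph{bouncing} if it moves inside the cage with
nonzero velocity and all atoms introduced so far are outgoing. Reflections with
ratio $1$ prolong such a motion for as long as we wish. The molecule then keeps
its speed and passes through every interior point of the cage in both
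directions.

\begin{lemma}[Launch]\label{lem:launch}
Let $\alpha<x<\beta$. There is a scenario in which the molecule starts at rest
at $x$, stays in $[\alpha,\beta]$ and is bouncing at the end, and in which all
atoms are incoming at time $0$. The second collision of this scenario is a
reflection.
\end{lemma}

\begin{proof}
Send in an atom $A$ with velocity $1$ from the left of the cage. After it hits
the molecule at $y_0:=x$, the atom has velocity $u_0:=\kappa$ and the molecule
has velocity $V_0:=1+\kappa$. We continue in rounds. At the start of round $k$,
the molecule and $A$ have just collided at $y_k\in(\alpha,\beta)$, and their
velocities satisfy $V_k>\max(0,u_k)$.

In round $k$ the molecule travels to $\beta$, where we reflect it with a ratio
$\theta_k$. If $A$ then leaves the cage through $\alpha$ before the molecule
can reach it, we stop, and the molecule is bouncing. Otherwise they meet at a
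point $y_{k+1}\in[\alpha,\beta)$, with relative speed
$g_k:=\theta_kV_k+u_k>0$. Their new velocities are
\begin{equation}\label{eq:round}
u_{k+1}=u_k-(1-\kappa)g_k,\qquad
V_{k+1}=u_{k+1}+g_k=\kappa\theta_kV_k+(1+\kappa)u_k .
\end{equation}
At most one value of $\theta_k$ gives $y_{k+1}=\alpha$. Since
$\kappa V_k\ne0$, at most one value gives $V_{k+1}=0$. We choose
$\theta_k\in[1,1/|\kappa|)$ different from these values, and so close to $1$
that $\prod_k\theta_k\le2$. If $V_{k+1}<0$, then $u_{k+1}<V_{k+1}<0$. In that
case $A$ leaves through $\alpha$ ahead of the molecule, and we again stop with
a bouncing molecule. If $V_{k+1}>0$, round $k+1$ begins.

Suppose there were infinitely many rounds. By \eqref{eq:round} the $u_k$
decrease. If they were all nonnegative, we would have
$g_{k+1}\ge V_{k+1}\ge g_k$, hence $u_{k+1}\le u_k-(1-\kappa)g_0$ for all $k$,
which is impossible. So $u_j<0$ for some $j$. From then on, $A$ moves to the
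left with speed at least $|u_j|$, so all later rounds take place within a
bounded time, and $y_k\le y_j$ for $k\ge j$.

On the other hand, the joint energy of $A$ and the molecule is preserved by
their collisions, and it grows by a factor of at most $\theta_k^2$ at the
reflection in round $k$. So the speed of the molecule is bounded. In each round
$k\ge j$ it covers at least the distance $\beta-y_j$, so the durations of these
rounds are bounded below. This is a contradiction.
\end{proof}

\begin{example}
The rounds are a variant of the billiard of two masses and a wall studied by
Galperin \cite{Galperin}. For $M=1/3$, with all ratios equal to $1$ and
$\alpha$ far enough to the left, the successive pairs $(u_k,V_k)$ are
$(\frac12,\frac32)$, $(-\frac12,\frac32)$ and $(-1,0)$. The molecule ends up at
rest, and the launch fails. This is the reason for allowing ratios other than
$1$.
\end{example}

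\begin{proposition}\label{prop:loop}
\leavevmode
\begin{enumerate}
\item Let $x,x_0\in(\alpha,\beta)$. There is a scenario in which the molecule
starts at rest at $x$, stays in $[\alpha,\beta]$ and ends at rest at $x_0$, and
in which all atoms are incoming at the start and outgoing at the end.
\item Let $\alpha<x<a$, and let $\beta>a$ be sufficiently close to $a$. There
is a scenario as in \textup{(1)}, with $x_0=x$, that involves one additional
atom. This atom starts at rest at $a$ and is outgoing at the end.
\end{enumerate}
In both cases the coefficient $o_i$ of Lemma~\ref{lem:stable} is nonzero for
one of the initially incoming atoms.
\end{proposition}

\begin{proof}
A \emph{landing} at $x_0$ is the time reversal of a launch from $x_0$. It
starts with a moving molecule and incoming atoms, and it ends with the molecule
at rest at $x_0$ and all atoms outgoing. Any bouncing motion can be continued
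by a landing. Indeed, rescale the velocities of the landing so that its initial
speed is that of the bouncing molecule. Then keep bouncing until the molecule
has the required position and direction. Extended backward along their lines,
the atoms of the landing stay outside the cage, and the atoms used earlier stay
outside it as well. So no further collisions arise.

The last two collisions of a landing are with an atom $W$ that has had no
previous collision, and then with the atom $A$. Let $\ell_{\mathrm{mol}}$ and
$\ell_A$ be the lines of the molecule and of $A$ just before the collision with
$W$. They do not involve the initial line $\ell_W$ of $W$. The final line of
the molecule is
\[
-\kappa\bigl(-\kappa\,\ell_{\mathrm{mol}}+(1+\kappa)\ell_W\bigr)
+(1+\kappa)\ell_A .
\]
So any scenario that ends with a landing has $o_W=-\kappa(1+\kappa)\ne0$.

For (1), follow a launch from $x$ by a landing at $x_0$.

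For (2), choose $\beta'$ and $\beta$ with $x<\beta'<a<\beta$ and
\begin{equation}\label{eq:narrow}
\beta-\beta'<2(x-\alpha)\min(M,1-\kappa).
\end{equation}
This is possible for every $\beta>a$ close enough to $a$. Launch the molecule
in the smaller cage $[\alpha,\beta']$. Let it bounce there, at some speed $U$,
until all atoms of the launch have left $[\alpha,\beta]$ and at least one
reflection with ratio $1$ has occurred at $\beta'$. Then omit the next
reflection at $\beta'$. At this moment the atom of the preceding reflection at
$\beta'$ has moved with speed $MU$ for the time $2(\beta'-\alpha)/U$. By
\eqref{eq:narrow} it is beyond $\beta$, and so are the atoms of all earlier
reflections at $\beta'$.

The molecule now hits the atom at $a$. That atom acquires the velocity
$(1-\kappa)U>0$, and the molecule acquires the velocity $-\kappa U\ne0$. If
$\kappa<0$, the molecule follows the atom at a lower speed, so the atom crosses
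$\beta$ first. If $\kappa>0$, the molecule moves to $\alpha$, where we reflect
it with ratio $1$. By the time it is back at $a$, the atom has covered the
distance $2(1-\kappa)(a-\alpha)/\kappa$, and it is beyond $\beta$ by
\eqref{eq:narrow}. In both cases the molecule is now bouncing in
$[\alpha,\beta]$, and we finish with a landing at $x$.

Finally, we start the whole motion early enough that every atom we have
introduced is initially outside $[\alpha,\beta]$. The molecule and the atom at
$a$ are at rest during this initial period.
\end{proof}

\begin{remark}
For $M=1$ a collision merely exchanges two velocities, so a resting particle
cannot be converted into a moving one without another taking its place.
Part~(2) of the proposition is then false.
\end{remark}

\section{Application: The past and the future are jointly ergodic}
\label{sec:joint}

Fix $\tau>0$ and a function $\psi$ as in Theorem~\ref{thm:joint}. We may assume
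that $\psi$ is bounded and Borel. It agrees a.e.\ with a Borel function of
$x_\omega|_{(-\infty,0]}$, and also with a Borel function of
$x_\omega|_{[\tau,\infty)}$. So there is a conull Borel set $G\subset X$ such
that
\begin{equation}\label{eq:saturated}
\omega,\omega'\in G,\quad
x_\omega=x_{\omega'}\text{ on }(-\infty,0]\text{ or on }[\tau,\infty)
\quad\Longrightarrow\quad\psi(\omega)=\psi(\omega').
\end{equation}
We may also assume that each state in $G$ is regular and satisfies
\eqref{eq:linear}, and that the initial positions of its atoms are distinct and
unbounded in both directions. By (I) and the Fubini theorem, the set
\[
G':=\{\omega\in G:\ \omega+\eta\in G\text{ for every $n$ and a.e.\ }
\eta\in(\R^2)^n\}
\]
is conull. A \emph{gap} of $\xi$ is an open interval between the initial
positions of two consecutive atoms.

The idea of the next lemma is that, compared with sufficiently fast added
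atoms, all particles of a given state are nearly at rest.

\begin{lemma}\label{lem:connect}
Let $\omega=(x,V,\xi)\in G'$, and let $I$ be the gap that contains $x$. Suppose
that either
\begin{enumerate}
\item $\xi^*=\xi$ and $x_0\in I$, or
\item $\xi^*=\xi\setminus\{(a,v_a)\}$, where $(a,v_a)$ is the atom at an
endpoint of $I$, and $x_0=x$.
\end{enumerate}
Then $x_0$ has a neighborhood $I_0$ such that
$\psi(x^*,V^*,\xi^*)=\psi(\omega)$ for Lebesgue-a.e.\
$(x^*,V^*)\in I_0\times\R$ with $(x^*,V^*,\xi^*)\in G$.
\end{lemma}

\begin{proof}
Take a cage $[\alpha,\beta]$ and a scenario on $[0,\sigma]$ from the
corresponding part of Proposition~\ref{prop:loop}, using its mirror image if
$a<x$. We can arrange that, for some $\delta>0$, no atom of $\xi^*$ starts in
$J:=[\alpha-\delta,\beta+\delta]$. Let $\ell_1,\dots,\ell_n$ be the initial
lines of the incoming atoms, numbered so that $o_n\ne0$. The other initial
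lines are $(x,0)$ and, in case (2), $(a,0)$. We denote their coefficients by
$o_0$ and $o_a$, and omit all terms involving $a$ in case (1).

By Lemma~\ref{lem:stable} there are a $c>0$ and a neighborhood $\mathcal N$ of
these initial data with the following properties. Every datum in $\mathcal N$
produces a scenario with the same sequence of collisions, in which the molecule
stays in $J$. At time $0$ the $n$ atoms are incoming with speeds greater than
$c$. At time $\sigma$ all atoms of the scenario are outgoing with speeds
greater than $c$.

\smallskip
\emph{Choice of the added atoms.} Given $s\in\N$, a target $(x^*,V^*)$ and
lines $\eta'=(\ell_1',\dots,\ell_{n-1}')$, define $\ell_n'$ by
\begin{equation}\label{eq:target}
o_0\,(x,V/s)+o_a\,(a,v_a/s)+\sum_{i=1}^no_i\,\ell_i'=(x^*,V^*/s).
\end{equation}
The unperturbed scenario satisfies the same relation with $x^*=x_0$, with
$\ell_i'=\ell_i$, and with $V$, $v_a$ and $V^*$ replaced by $0$. Hence there
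are neighborhoods $I_0\subset(\alpha,\beta)$ of $x_0$ and $\mathcal U$ of
$(\ell_1,\dots,\ell_{n-1})$ with this property: for every
$(x^*,V^*)\in I_0\times\R$ and all sufficiently large $s$, the datum
\[
(x,V/s),\quad(a,v_a/s),\quad\ell_1',\dots,\ell_n'
\]
lies in $\mathcal N$ for all $\eta'\in\mathcal U$.

Let $\eta$ consist of $\ell_1',\dots,\ell_n'$ with their velocities multiplied
by $s$. For fixed $s$, the map $(x^*,V^*,\eta')\mapsto\eta$ is an affine
bijection of $\R^{2n}$. Since $\omega\in G'$, the Fubini theorem shows that
almost every target satisfies
\begin{equation}\label{eq:good}
\omega+\eta\in G\quad\text{for every $s\in\N$ and a.e.\ }\eta'.
\end{equation}
Fix such a target in $I_0\times\R$ with $\omega^*:=(x^*,V^*,\xi^*)\in G$. We
claim that if $s$ is large, $\eta'\in\mathcal U$ and $z:=\omega+\eta\in G$,
then
\begin{equation}\label{eq:bracket}
x_z=x_\omega\ \text{ on }(-\infty,0],\qquad
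x_z=x_{\omega^*}\ \text{ on }[\sigma/s,\infty).
\end{equation}
Here the lower bound on $s$ does not depend on $\eta'$. Given the claim, take
$s\ge\sigma/\tau$ and choose $\eta'\in\mathcal U$ by \eqref{eq:good}. Then
\eqref{eq:saturated} gives $\psi(\omega)=\psi(z)=\psi(\omega^*)$, as required.

\smallskip
\emph{The past.} An added atom that starts to the right of the cage lies to the
right of $\beta+cs|t|$ at every time $t\le0$. By \eqref{eq:linear},
$x_\omega(t)\le x+C_\omega|t|$. The left side is symmetric. So once
$cs>C_\omega$, no added line meets the past trajectory of $\omega$, and the
first half of \eqref{eq:bracket} holds.

\smallskip
\emph{The maneuver.} Only finitely many lines of $\xi^*$ visit $J$ during
$[0,1]$, and none is in $J$ at time $0$. So for large $s$ none of them visits
$J$ during $[0,\sigma/s]$. In this time interval $z$ therefore performs a
scenario from $\mathcal N$, accelerated by the factor $s$, while the atoms of
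$\xi^*$ move freely. By \eqref{eq:target}, the molecule ends on the line
$(x^*,V^*)$. For large $s$ this line stays in $J$ during $[0,\sigma/s]$, so
$\omega^*$ has no collision in this interval. Consequently, at time $\sigma/s$
the system $z$ consists of the system $\omega^*$ together with the atoms of the
scenario. The latter are outgoing, with speeds greater than $cs$.

\smallskip
\emph{The future.} If one of these atoms is to the right of the cage, then its
line lies to the right of $\beta+cs(t-\sigma/s)$ for $t\ge\sigma/s$. On the
other hand,
\[
x_{\omega^*}(t)\le x^*+C_{\omega^*}\sigma/s+C_{\omega^*}(t-\sigma/s).
\]
Since $x^*<\beta$, the two do not meet if $s$ is large. Again the left side is
symmetric. So the atoms of the scenario never collide after time $\sigma/s$,
and the second half of \eqref{eq:bracket} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:joint}]
Let $\Xi$ be the set of configurations $\xi$ such that, for every finite
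$\zeta\subset\xi$, we have $(x,V,\xi\setminus\zeta)\in G'$ for a.e.\ $(x,V)$.
It is conull by the Fubini theorem and (D), and it is closed under the removal
of finitely many atoms.

Let $\xi\in\Xi$, and let $I$ be a gap of $\xi$. Choose $(x,V)\in I\times\R$
with $(x,V,\xi)\in G'$. Countably many of the neighborhoods from
Lemma~\ref{lem:connect}(1) cover $I$. So $\psi(\cdot,\cdot,\xi)$ is a.e.\ equal
to a constant $c(\xi,I)$ on $I\times\R$.

Now let $\ell$ be an atom of $\xi$. Let $I_-$ and $I_+$ be the gaps on its two
sides, and let $\widehat I$ be the gap of $\xi\setminus\{\ell\}$ that contains
both. Apply Lemma~\ref{lem:connect}(2) to a typical point of $I_-\times\R$ and
to one of $I_+\times\R$. This gives
\[
c(\xi,I_-)=c(\xi\setminus\{\ell\},\widehat I\,)=c(\xi,I_+).
\]
Thus $c(\xi,I)$ does not depend on $I$. It equals the Borel function
\[
c(\xi):=\int_0^1\!\!\int\psi(x,V,\xi)\,\gamma_M(dV)\,dx,
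\]
and on $\Xi$ this function is unchanged by the removal of finitely many atoms.
In particular, for every $K$ it agrees a.e.\ with a function of the atoms that
start outside $[-K,K]$. By the Kolmogorov zero--one law, $c$ is constant a.e.,
and hence so is $\psi$.
\end{proof}

\end{document}
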